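\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\med}{\mathrm{med}}
\newcommand{\bv}{\mathbf v}

\begin{document}

\title[NLS on $\mathbb S^2$ below the Gaussian free field]{NLS on the $2d$ sphere is almost surely locally well-posed below the regularity of the Gaussian free field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove almost sure local well-posedness of the Wick ordered cubic Schr\"odinger equation on the two-dimensional sphere for Gaussian data with covariance $(1-\Delta)^{-\alpha}$, $\frac34<\alpha\le1$. This reaches all Sobolev regularities above $-\frac14$. The existing theory requires positive regularity, and an extension to the Gaussian free field ($\alpha=1$) has been announced. The solution is a data-dependent unitary rotation of the initial datum plus a smoother remainder. We estimate the nonlinearity for all admissible rotations at once, by means of a metric entropy bound. No independence between the rotation and the data is needed, and the solution is obtained from a single contraction argument.
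\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Context}

How far below its deterministic threshold can a nonlinear Schr\"odinger equation be solved when the data are random and the geometry is not flat? We study this question in the model case of the cubic equation on the round sphere.

\subsubsection{The deterministic problem}

Burq, G\'erard and Tzvetkov proved that the cubic equation is locally well-posed in $H^s$ for $s>\frac12$ on every closed surface \cite{BGT04}, and for $s>\frac14$ on $\Sph$ \cite{BGT05}. Below $\frac14$, spherical harmonics that concentrate on a great circle destroy the uniform continuity of the flow \cite{BGT02,Ban}.

\subsubsection{Random initial data}

On a surface, a Gaussian field with covariance $(1-\Delta)^{-\alpha}$ just fails to belong to $H^{\alpha-1}$. The value $\alpha=1$ gives the Gaussian free field, on which the Gibbs measure is built. On the flat torus, Bourgain \cite{Bou} solved the Wick ordered cubic equation for $\alpha=1$ by showing that the solution is a smoother perturbation of the linear evolution. Deng, Nahmod and Yue \cite{DNY2} reached all $\alpha>\frac12$, the full subcritical range for the probabilistic scaling.

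Burq, Camps, Latocca, Sun and Tzvetkov \cite{BCLST} found that Bourgain's mechanism is absent on the sphere: for every $\alpha>\frac12$, the second Picard iterate is no smoother than the data. Burq, Camps, Sun and Tzvetkov \cite{BCST1} then proved almost sure local well-posedness for $\alpha>1$. They absorbed the singular interaction into unitary random averaging operators, built by induction on frequencies as in \cite{Bri,DNY1,DNY3}. They have announced the case $\alpha=1$ \cite{BCST1,BCST2}, and in \cite{BCST3} they went below the Gibbs regularity for radial data on the three-dimensional ball. To our knowledge, no well-posedness result is available on $\Sph$ for any $\alpha<1$.

\subsection{Set up and main results}

The sphere has total area $1$, and $\|\cdot\|$ denotes the $L^2$ norm or the operator norm on $L^2$. Let $E_n$ be the space of spherical harmonics of degree $n\ge0$, of dimension $d_n=2n+1$, and let $\pi_n$ be the orthogonal projector onto it. The operator $L=1-\Delta$ equals $\lambda_n^2=n^2+n+1$ on $E_n$. We study
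\begin{equation}\label{NLS}\tag{NLS}
i\partial_tu-Lu=\kappa\,\mathcal N(u),\qquad \mathcal N(u)=\big(|u|^2-2\|u\|^2\big)u,\qquad\kappa=\pm1.
\end{equation}
By conservation of mass, smooth solutions differ from those of the usual cubic equation only by a time-dependent phase. The random datum is
\[
\phi_\alpha=\sum_{n\ge0}\lambda_n^{-\alpha}g_n,
\]
where the $g_n$ are independent standard complex Gaussian vectors of $E_n$. We identify a bounded sequence $\chi=(\chi_n)$ with the multiplier $\sum\chi_n\pi_n$, and we set $P_{\le N}=\sum_{n\le N}\pi_n$.

\begin{theorem}\label{thm:main}
Let $\frac34<\alpha\le1$ and $\frac14<s<\alpha-\frac12$. There is a random time $T$, with $\mathbb P(T<\tau)\le C\exp(-c\tau^{-\theta})$ for some $C,c,\theta>0$, such that almost surely there exists $u$ with the following properties.
\begin{enumerate}
\item Let $(\chi^j)$ be any sequence of finitely supported multipliers with $|\chi^j_n|\le1$ and $\lim_j\chi_n^j=1$ for each $n$. The smooth solutions of \eqref{NLS} with data $\chi^j\phi_\alpha$ exist on $[-T,T]$ and converge to $u$ in $C([-T,T];H^\sigma)$ for all $\sigma<\alpha-1$.
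\item The limit solves the equation: in $C([-T,T];H^{-1})$,
\[
u(t)=e^{-itL}\phi_\alpha-i\kappa\lim_{N\to\infty}\int_0^te^{-i(t-t')L}\mathcal N\big(P_{\le N}u(t')\big)\,dt'.
\]
\item One has $u(t)=e^{-itL}\big(U(t)\phi_\alpha+w(t)\big)$, where $U(t)$ is unitary and commutes with $\Delta$, and $w\in C([-T,T];H^s)$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:main} follows from a Lipschitz estimate for smooth solutions. For $N$ a power of two, we write $n\sim N$ if $N\le n+1<2N$, and we set
\[
P_N=\sum_{n\sim N}\pi_n,\qquad \|f\|_{B^s}=\sum_NN^s\|P_Nf\|.
\]
Thus $H^{s'}\subset B^s\subset H^s$ for $s'>s$.

\begin{theorem}\label{thm:lip}
Let $\alpha,s$ be as above. There are $c,C,q>0$ and a random variable $\Xi\ge1$ with $\E\exp(c\,\Xi^{2/3})<\infty$ such that the following holds whenever $\Xi<\infty$. Let $\Lambda\ge1$ and $T=c(\Lambda^2\Xi)^{-q}$. If $\chi$ is finitely supported, $w_0$ is smooth and $\|\chi\|_{\ell^\infty}+\|w_0\|_{B^s}\le\Lambda$, then the smooth solution of \eqref{NLS} with datum $\chi\phi_\alpha+w_0$ exists on $[-T,T]$. It can be written
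\[
u(t)=e^{-itL}\big(U(t)\phi_\alpha+w(t)\big),\qquad [U(t),\Delta]=0,\qquad U(t)U(t)^*=|\chi|^2,
\]
with $(U,w)(0)=(\chi,w_0)$, in such a way that any two of these solutions satisfy
\[
\sup_{|t|\le T}\big(\|U(t)-U'(t)\|+\|w(t)-w'(t)\|_{B^s}\big)\le C\big(\|\chi-\chi'\|_{\ell^\infty}+\|w_0-w_0'\|_{B^s}\big).
\]
\end{theorem}

Some comments are in order.
\begin{itemize}
\item One event of full probability serves for all spectral regularizations and for both signs of the nonlinearity. Theorem \ref{thm:lip} also gives the continuity at the origin that Oh and Tzvetkov \cite{OT} include in their notion of probabilistic well-posedness.
\item The results are local in time, and we make no claim for $\frac12<\alpha\le\frac34$. The method stops at $\frac34$ for two reasons. The regularity $\alpha-\frac12$ of the remainder meets the deterministic threshold $\frac14$. Moreover, the resonant potential $\sum_n\lambda_n^{-2\alpha}(|g_n|^2-\|g_n\|^2)$, whose pointwise variance is $\sum_n\lambda_n^{-4\alpha}(d_n^2-d_n)$, no longer converges in mean square.
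\end{itemize}

The use of unitary operators on each $E_n$ comes from \cite{BCST1}. In our ansatz, $U$ is generated by $\sum_n\pi_nV\pi_n$ with $V=|u|^2-\|u\|^2$, up to a harmless multiplier. It therefore depends on all of $\phi_\alpha$. The inductive scheme of \cite{Bri,DNY1,BCST1} is designed to avoid such a dependence. We keep the dependence, and prove the multilinear estimates simultaneously for all $U$ in a deterministic Banach algebra.

This is possible because the algebra is small. At frequency $N$ its generators have a metric entropy integral of size about $N^{1/2}$, whereas the datum has about $N^2$ degrees of freedom. As a result, the supremum over $U$ costs no more than perturbing $P_N\phi_\alpha$ by an arbitrary function of norm about $N^{1/2-\alpha}$. Such a perturbation is as regular as the remainder $w$. It then remains to prove estimates for independent Gaussian inputs and arbitrary smoother inputs. These rest on representation theory and on a bound for the product of one random and three arbitrary spherical harmonics (Proposition \ref{prop:star}).

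The probabilistic tools are classical. Decoupling followed by chaining is the method of Krahmer, Mendelson and Rauhut \cite{KMR} for suprema of chaos processes. Bounding random operators by flattenings of a tensor is the random tensor estimate of \cite{DNY2}; see \cite{Kan} for its derivation from the noncommutative Khintchine inequality.

\subsection*{Organization of the article}
Section \ref{sec:sph} contains the deterministic facts on spherical harmonics. Section \ref{sec:prep} introduces the Gaussian tools, the decomposition of the nonlinearity and the algebra of averaging operators. The multilinear estimates are proved in Section \ref{sec:multi}, and both theorems in Section \ref{sec:proof}.

\section{Spherical harmonics}\label{sec:sph}

We write $\jb k=1+|k|$, and $A\approx B$ when $A\lesssim B\lesssim A$. The number $\eps>0$ is arbitrarily small and may change from line to line. Implicit constants may depend on $\alpha$, $s$ and $\eps$.

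\subsection{Products of spherical harmonics}

The $E_n$ are inequivalent irreducible representations of $SO(3)$. The product $E_n\otimes E_{n'}$ consists of one copy of $E_\ell$ for each $|n-n'|\le\ell\le n+n'$. Each $E_n$ is stable under complex conjugation, so conjugates play no role in the size of the multilinear forms below.

Consider a multilinear form on a product of finite-dimensional Hilbert spaces, and split its arguments into two groups. We call \emph{flattening} the resulting bilinear form on the two Hilbert tensor products. Schur's lemma gives the following rule.
\begin{itemize}
\item[(S)] Suppose that the form is rotation invariant, and that one argument ranges over a sum of distinct spaces $E_n$. Let $H_n$ be the Hilbert--Schmidt norm of the form when this argument is restricted to $E_n$. Then the flattening that isolates this argument has squared norm $\max_nH_n^2/d_n$.
\end{itemize}
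For $\vec n=(n_0,n_1,n_2,n_3)$ and $f_i\in E_{n_i}$, set
\[
\Psi_{\vec n}(f_0,f_1,f_2,f_3)=\int_{\Sph}f_0f_1f_2f_3,\qquad \Pi(\vec n)=\prod_{i=0}^3\jb{n_i}^{1/2}.
\]
This form vanishes unless each $n_i$ is at most the sum of the three others.

By Schur's lemma again, for $f\in E_n$ and $f'\in E_{n'}$ we have $\pi_\ell(ff')=c_\ell\,\mathsf C_\ell(f\otimes f')$. Here $c_\ell\ge0$, and $\mathsf C_\ell:E_n\otimes E_{n'}\to E_\ell$ is equivariant, isometric on the copy of $E_\ell$, and zero on its orthogonal complement. If there is no such copy, $c_\ell$ and $\mathsf C_\ell$ are zero. Applying this to $(n_0,n_1)$ and to $(n_2,n_3)$, and setting $\beta_\ell=c_\ell c_\ell'$, we get
\begin{equation}\label{eq:CG}
\Psi_{\vec n}(f_0,f_1,f_2,f_3)=\sum_\ell\beta_\ell\int_{\Sph}\mathsf C_\ell(f_0\otimes f_1)\,\mathsf C'_\ell(f_2\otimes f_3),\qquad \|\Psi_{\vec n}\|_{\HS}^2=\sum_\ell d_\ell\beta_\ell^2.
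\end{equation}

\begin{lemma}\label{lem:Psi}
We have $\|\Psi_{\vec n}\|_{\HS}^2\lesssim\Pi(\vec n)\log(2+\min_in_i)$. For $i\ne j$, the flattening of $\Psi_{\vec n}$ that separates the arguments $i,j$ from the other two has squared norm $\lesssim\Pi(\vec n)/\jb{n_i-n_j}$.
\end{lemma}

\begin{proof}
The kernel of $\pi_n$ is $d_n\mathsf P_n(x\cdot y)$, where the Legendre polynomial satisfies
\[
|\mathsf P_n(\cos\vartheta)|\lesssim\min\big(1,(\jb n\sin\vartheta)^{-1/2}\big)
\]
by \cite[Theorem 7.3.3]{Sze}. Hence
\[
\|\Psi_{\vec n}\|_{\HS}^2=\frac12\int_{-1}^1\prod_id_{n_i}\mathsf P_{n_i}\lesssim\Pi(\vec n)\int_0^\pi\min\Big(\frac{\jb{\min_in_i}^{1/2}}{(\sin\vartheta)^{1/2}},\frac1{\sin\vartheta}\Big)d\vartheta,
\]
which gives the first bound. Computing the Hilbert--Schmidt norm of $c_\ell\mathsf C_\ell$ in the same way gives
\[
c_\ell^2=\frac{d_nd_{n'}}2\int_{-1}^1\mathsf P_n\mathsf P_{n'}\mathsf P_\ell\lesssim\Big(\frac{\jb n\jb{n'}}{\jb\ell}\Big)^{1/2}.
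\]
So $\beta_\ell^2\lesssim\Pi(\vec n)/\jb\ell$. By \eqref{eq:CG}, the flattening $01|23$ has norm $\max_\ell\beta_\ell$, and only $\ell\ge|n_0-n_1|$ contribute. The other flattenings follow by symmetry.
\end{proof}

We also use the bilinear eigenfunction estimate of \cite{BGT05}:
\begin{equation}\label{eq:BGT}
\|ff'\|\lesssim\jb{\min(n,n')}^{1/4}\|f\|\|f'\|,\qquad f\in E_n,\ f'\in E_{n'}.
\end{equation}

\subsection{Counting resonant quadruples}

Set
\[
\Omega(\vec n)=\lambda_{n_0}^2-\lambda_{n_1}^2+\lambda_{n_2}^2-\lambda_{n_3}^2,\qquad \eta(\vec n)=1-\mathbf 1_{n_1=n_0}-\mathbf 1_{n_3=n_0}.
\]
Thus $\eta(\vec n)\ne0$ exactly when $n_0\notin\{n_1,n_3\}$ or $n_0=n_1=n_3$. Given dyadic numbers $N_0,\dots,N_3$, let $N_{\max}\ge N_{\med}\ge N_{\min}$ be the rearrangement of $N_1,N_2,N_3$. We assume $N_0\lesssim N_{\max}$. For $\Omega\in\mathbb Z$, let
\[
\Gamma=\{\vec n:\ n_i\sim N_i,\ \Omega(\vec n)=\Omega,\ \eta(\vec n)\ne0\}.
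\]

\begin{lemma}\label{lem:count}
The following bounds are uniform in $\Omega$.
\begin{enumerate}
\item[(a)] If two of $n_1,n_2,n_3$ are prescribed, there are $O(N_{\max}^\eps)$ elements of $\Gamma$.
\item[(b)] If $n_0$ is prescribed, there are $O(N_{\max}^\eps N_{\med})$ elements of $\Gamma$.
\item[(c)] If $\{j,k,l\}=\{1,2,3\}$ and $n_0,n_j$ are prescribed, there are $O(N_{\max}^\eps+N_k\mathbf 1_{N_k=N_l})$ elements of $\Gamma$.
\item[(d)] For nonnegative sequences $\xi_i$, we have $\sum_\Gamma\prod_{i=0}^3\xi_i(n_i)\lesssim N_{\med}^\eps\prod_{i=0}^3\|\xi_i\|_{\ell^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $4\lambda_n^2=(2n+1)^2+3$. By the divisor bounds in $\mathbb Z$ and $\mathbb Z[i]$, an equation $\lambda_n^2\pm\lambda_{n'}^2=\tau$ has $O(N_{\max}^\eps)$ solutions with $n,n'\lesssim N_{\max}$. The only exception is the equation $\lambda_n^2-\lambda_{n'}^2=0$, that is, $n=n'$. This proves (c). In (a), the exception forces $n_0\in\{n_1,n_3\}$, hence $n_0=n_1=n_3$, and $\vec n$ is then determined. For (b), choose the index of frequency $N_{\min}$. The exception occurs for at most one choice, and then leaves at most $N_{\med}$ solutions.

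Part (d) is the argument of \cite{BGT05}. Let $A_i(t)=\sum_{n\sim N_i}\xi_i(n)e^{it\lambda_n^2}$. The sum is at most
\[
\frac1{2\pi}\int_0^{2\pi}|A_0A_1A_2A_3|\le\|A_0A_{\min}\|_{L^2_t}\|A_{\max}A_{\med}\|_{L^2_t}.
\]
For $N\ge N'$, the equation $\lambda_n^2+\lambda_{n'}^2=\tau$ has $O(N'^\eps)$ solutions with $n\sim N$ and $n'\sim N'$. Indeed, there are $O(1)$ solutions if $N\ge N'^2$, and the divisor bound applies otherwise. Plancherel's theorem and the Cauchy--Schwarz inequality conclude.
\end{proof}

\section{Preparations}\label{sec:prep}

\subsection{Gaussian inequalities}

We use four standard facts. Below, $g$ is a standard Gaussian vector in a finite-dimensional Hilbert space.
\begin{itemize}
\item[(G1)] \emph{Hypercontractivity} \cite[Chapter 3]{dlPG}. If $F$ is a polynomial of degree at most $3$ with values in a normed space, then $(\E\|F(g)\|^p)^{1/p}\le Cp^{3/2}\,\E\|F(g)\|$ for $p\ge1$.
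\item[(G2)] \emph{Concentration} \cite[Chapter 1]{LT}. If $F_1,\dots,F_k$ are real and $1$-Lipschitz, then $\E\max_iF_i(g)\le\max_i\E F_i(g)+C\sqrt{\log k}$.
\item[(G3)] \emph{Noncommutative Khintchine inequality} \cite[Section 9.8]{Pis}. If $X$ is a matrix of size at most $d$ that depends linearly on $g$, then for $p\ge2$,
\[
(\E\|X\|^p)^{1/p}\le C\sqrt p\,d^{1/p}\max\big(\|\E XX^*\|,\|\E X^*X\|\big)^{1/2}.
\]
Suppose instead that $X$ is bilinear in two independent Gaussian vectors of dimension at most $d$. Applying the inequality twice gives the bound $Cp\,d^{3/p}$ times the largest norm among the four flattenings of the coefficient tensor that separate the row index from the column index.
\item[(G4)] \emph{Dual Sudakov inequality} \cite{PT}, \cite[Section 3.3]{LT}. For any seminorm $\mathsf p$, the Euclidean unit ball is covered by at most $\exp\big(Cr^{-2}(\E\,\mathsf p(g))^2\big)$ balls of $\mathsf p$-radius $r$.
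\end{itemize}
A random variable $Z$ is \emph{tame at scale $M$} if $(\E|Z|^p)^{1/p}\le C_{p,\eps}M^\eps$ for all $p<\infty$ and $\eps>0$, with constants independent of all frequencies. A product of boundedly many tame variables is tame, and so is a maximum of $O(M^C)$ of them.

\subsection{One random and three arbitrary spherical harmonics}

When all degrees are comparable, the next bound says that $g_m$, whose norm is about $m^{1/2}$, contributes no more than a unit vector does in \eqref{eq:BGT}. It is important that the random constant does not depend on the other three degrees.

\begin{proposition}\label{prop:star}
There is a random variable $Z_m$, tame at scale $\jb m$, such that $\|g_m\|_{L^\infty}\le Z_m\jb m^{1/2}$ and
\begin{equation}\label{eq:star}
\Big|\int_{\Sph}g_mf_1f_2f_3\Big|\le Z_m\Big(\frac{\jb m\jb{n_1}\jb{n_3}}{\jb{n_2}}\Big)^{1/4}\|f_1\|\|f_2\|\|f_3\|
\end{equation}
for all $n_1\ge n_2\ge n_3$ and all $f_i\in E_{n_i}$.
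\end{proposition}

\begin{proof}
Write $g=g_m$. Let $(Y_{m,k})_{|k|\le m}$ be the usual orthonormal basis of $E_m$, made of eigenvectors of the rotations about $e_3$, and set
\[
Z'=\sup_{R\in SO(3),\,|k|\le m}|\langle g,RY_{m,k}\rangle|.
\]
Each of these coefficients is a standard Gaussian, and is $Cm\|g\|$-Lipschitz in $R$. A net of $SO(3)$ of mesh $\jb m^{-2}$ shows that $Z'$ is tame. Since $g(Re_3)=d_m^{1/2}\langle g,RY_{m,0}\rangle$, the $L^\infty$ bound follows.

\medskip
\noindent\textbf{Step 1: reduction to a Gaussian matrix.}
We use \eqref{eq:CG} with $n_0=m$ and unit vectors $f_i$. We may assume $\Psi_{\vec n}\neq0$. By Lemma \ref{lem:Psi},
\[
\tau:=\frac{\|\Psi_{\vec n}\|_{\HS}^2}{d_{n_2}}\lesssim\log(2+m)\Big(\frac{\jb m\jb{n_1}\jb{n_3}}{\jb{n_2}}\Big)^{1/2}.
\]
Define $X=X(g):E_{n_1}\to\bigoplus_{\ell\le m+n_1}E_\ell$ by
\[
Xf=\big(\min(\beta_\ell,\tau^{1/2})\,\mathsf C_\ell(g\otimes f)\big)_\ell.
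\]
We have $\sum_\ell\|\mathsf C'_\ell(f_2\otimes f_3)\|^2\le1$, and (S) gives $\|\mathsf C'_\ell(f_2\otimes f_3)\|^2\le d_\ell/d_{n_2}$. By \eqref{eq:CG} and the Cauchy--Schwarz inequality,
\[
\Big|\int gf_1f_2f_3\Big|^2\le\|X\|^2\sum_\ell\Big(1+\frac{\beta_\ell^2}\tau\Big)\|\mathsf C'_\ell(f_2\otimes f_3)\|^2\le2\|X\|^2.
\]
It remains to bound $\|X\|\tau^{-1/2}$ by a tame variable, uniformly in $n_1,n_2,n_3$.

The operator $\E XX^*$ is block diagonal, with blocks of norm at most $\min(\beta_\ell^2,\tau)$. By Schur's lemma, $\E X^*X$ is a scalar, at most $d_{n_1}^{-1}\sum_\ell d_\ell\beta_\ell^2$. Since $n_1\ge n_2$, we obtain
\begin{equation}\label{eq:var}
\|\E XX^*\|\le\tau,\qquad\|\E X^*X\|\le\tau.
\end{equation}
Let $C_0$ be a large constant. In the range $n_1\le C_0\jb m^4$, both the number of triples and the size of the matrices are polynomial in $\jb m$. So (G3) settles this range.

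\medskip
\noindent\textbf{Step 2: large degrees.}
Let $n=n_1>C_0\jb m^4$ and $H=X^*X$. We show that $\|H\|$ is nearly attained on highest weight spherical harmonics, using Berezin's symbol calculus \cite{Ber}.

Rotations act on $\operatorname{End}(E_n)$ by conjugation, with one component of each degree $\ell\le2n$. Let $H_\ell$ be the components of $H$. Since $H$ is the image of $g\otimes\bar g$ under an equivariant linear map, $H_\ell=0$ for $\ell>2m$. The character formula for isotypic projections gives $\|H_\ell\|\le d_\ell\|H\|$.

Let $\psi=Y_{n,n}$. For $y=Re_3$, let $\psi_y=R\psi$, which is defined up to a phase. Define $\Sigma:\operatorname{End}(E_n)\to L^2(\Sph)$ by $\Sigma H(y)=\langle H\psi_y,\psi_y\rangle$. Its adjoint is $\Sigma^*b=\int b(y)\,\psi_y\psi_y^*\,dy$. By Schur's lemma $d_n\Sigma^*1=\mathrm{Id}$, so that
\[
\|d_n\Sigma^*\Sigma H\|\le\sup_y\Sigma H(y).
\]
The equivariant operators $d_n\Sigma^*\Sigma$ and $d_n\Sigma\Sigma^*$ act in degree $\ell\le 2n$ by the same scalar $\mu_\ell$. The second one has kernel $d_n|\langle\psi_y,\psi_{y'}\rangle|^2=d_n\big(\frac{1+y\cdot y'}2\big)^{2n}$. Since $|\mathsf P_\ell'|\le\ell(\ell+1)/2$ on $[-1,1]$, we get
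\[
\mu_\ell=d_n\int_0^1(1-r)^{2n}\mathsf P_\ell(1-2r)\,dr,\qquad|1-\mu_\ell|\le\frac{\ell(\ell+1)}{2n+2}.
\]
Hence $\|H-d_n\Sigma^*\Sigma H\|\le C\jb m^4n^{-1}\|H\|\le\frac12\|H\|$ if $C_0$ is large. By equivariance,
\[
\|X\|^2\le2\sup_R\|X(g)R\psi\|^2=2\sup_R\|X(R^{-1}g)\psi\|^2.
\]
The vectors $X(Y_{m,k})\psi$ have distinct weights under rotations about $e_3$, so they are orthogonal. Their squared norms add up to $\E\|X\psi\|^2\le\tau$, by \eqref{eq:var}. Therefore $\|X\|^2\le2\tau Z'^2$, which completes the proof.
\end{proof}

\subsection{Decomposition of the nonlinearity}

For $\Omega\in\mathbb Z$, define
\begin{align*}
\mathcal R_\Omega(f_1,f_2,f_3)&=\sum_{\Omega(\vec n)=\Omega}\eta(\vec n)\,\pi_{n_0}\big(\pi_{n_1}f_1\,\overline{\pi_{n_2}f_2}\,\pi_{n_3}f_3\big),\\
\mathcal V_\Omega(f_2,f_3)&=\sum_{\lambda_{n_2}^2-\lambda_{n_3}^2=\Omega}(1-\pi_0)\big(\overline{\pi_{n_2}f_2}\,\pi_{n_3}f_3\big).
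\end{align*}
For a function $V$, viewed as a multiplication operator, set $\mathcal D(V)=\sum_n\pi_nV\pi_n$. Let $v$ be smooth and $u=e^{-itL}v$. The identity $1=\eta(\vec n)+\mathbf 1_{n_1=n_0}+\mathbf 1_{n_3=n_0}$ gives
\begin{equation}\label{eq:dec}
e^{itL}\mathcal N(u)=2\mathcal D(V)v+\sum_\Omega e^{it\Omega}\mathcal R_\Omega(v,v,v),
\end{equation}
where
\[
V=\sum_\Omega e^{it\Omega}\mathcal V_\Omega(v,v)=|u|^2-\|u\|^2.
\]
The term $2\mathcal D(V)v$ contains the singular interaction found in \cite{BCLST}. We measure potentials in the Banach space $\mathcal Y$ with norm
\[
\|V\|_{\mathcal Y}=\|V\|_{L^2}+\sup_n\|\pi_nV\pi_n\|.
\]
Note that $\|V\|_{\mathcal Y}\le2\|V\|_{L^\infty}$, that $1-\pi_0$ is bounded on $\mathcal Y$, and that $\|\mathcal D(V)\|_{B^s\to B^s}\le\|V\|_{\mathcal Y}$.

\subsection{An algebra of averaging operators}

Let
\[
\mathcal G=\{\mathcal D(V):\|V\|_{\mathcal Y}\le1\}\cup\{\chi:\|\chi\|_{\ell^\infty}\le1\},\qquad
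\mathcal S=\{2^{-k}G_1\cdots G_k:\ k\ge1,\ G_i\in\mathcal G\}.
\]
Let $\mathcal A$ be the space of operators $A=\sum_jc_jS_j$ with $S_j\in\mathcal S$ and $\sum|c_j|<\infty$. Its norm is the infimum of $\sum|c_j|$ over such representations. Since $\mathcal S$ is stable under products, $\mathcal A$ is a Banach algebra. Its elements commute with every $\pi_n$, and
\begin{equation}\label{eq:A}
\|A\|\le\|A\|_{\mathcal A},\qquad\|\mathcal D(V)\|_{\mathcal A}\le2\|V\|_{\mathcal Y},\qquad\|\chi\|_{\mathcal A}\le2\|\chi\|_{\ell^\infty}.
\end{equation}
The next lemma takes the place of the independence between averaging operators and data.

\begin{lemma}\label{lem:chain}
Let $g$ be a standard Gaussian vector of $\mathcal H_N=P_NL^2$, and let $\mathsf p$ be any seminorm on $\mathcal H_N$. Then
\[
\E\sup_{S\in\mathcal S}\mathsf p(Sg)\lesssim\E\,\mathsf p(g)+N^{\frac12+\eps}\sup_{h\in\mathcal H_N,\ \|h\|\le1}\mathsf p(h).
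\]
\end{lemma}

\begin{proof}
All operators are restricted to $\mathcal H_N$. For a set $\mathcal F$ of operators and $0<r\le1$, let $\mathsf h(\mathcal F,r)$ be the logarithm of the least cardinality of an $r$-net contained in $\mathcal F$, for the operator norm. We first claim that
\begin{equation}\label{eq:entG}
\mathsf h(\mathcal G,r)\lesssim\min\big(N^{1+\eps}r^{-2},\,N^2\log(3/r)\big).
\end{equation}
The multipliers span a space of dimension $N$, so they contribute $O(N\log(3/r))$. The operator $\mathcal D(V)$ depends only on $P_{\le4N}V$, so a volume argument gives the second bound in \eqref{eq:entG}.

For the first bound, let $G$ be a standard Gaussian vector of $P_{\le4N}L^2$, and let $X=\pi_nG\pi_n$ with $n\sim N$. By rotation invariance, $\E XX^*$ and $\E X^*X$ both equal the scalar
\[
d_n^{-1}\E\|X\|_{\HS}^2=d_n^{-1}\sum_{j,k}\|Y_{n,j}\overline{Y_{n,k}}\|^2=d_n.
\]
Here we used $\sum_k|Y_{n,k}|^2=d_n$. By (G3), $\E\max_{n\sim N}\|\pi_nG\pi_n\|\lesssim N^{1/2+\eps}$. Since $\|V\|_{L^2}\le\|V\|_{\mathcal Y}$, (G4) gives \eqref{eq:entG}.

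An element $2^{-k}G_1\cdots G_k$ of $\mathcal S$ is within $r$ of $0$ if $2^{-k}\le r$. Otherwise, replacing each $G_i$ by a point of an $r$-net of $\mathcal G$ moves it by at most $k2^{-k}r\le r$. Hence $\mathsf h(\mathcal S,r)\lesssim\log(2/r)\,(1+\mathsf h(\mathcal G,r))$. Using the first bound of \eqref{eq:entG} when $2^j\le N$ and the second otherwise, we get
\begin{equation}\label{eq:dudley}
\sum_{j\ge1}2^{-j}\mathsf h(\mathcal S,2^{-j})^{1/2}\lesssim N^{\frac12+\eps}.
\end{equation}

Let $\varsigma=\sup_{\|h\|\le1}\mathsf p(h)$, and let $B$ be an operator with $\|B\|\le r$. The function $\mathsf p(B\,\cdot)$ is $r\varsigma$-Lipschitz. Moreover $\E\,\mathsf p(Bg)\le r\,\E\,\mathsf p(g)$. This follows from Jensen's inequality, because $Bg+(r^2-BB^*)^{1/2}g'$ has the law of $rg$ when $g'$ is an independent copy of $g$.

Write $S=\sum_{j\ge1}(S_j-S_{j-1})$, where $S_0=0$ and $S_j$ is a nearest point to $S$ in a minimal $2^{-j}$-net of $\mathcal S$. The $j$-th increment has norm at most $3\cdot2^{-j}$, and takes at most $\exp(2\mathsf h(\mathcal S,2^{-j}))$ values. By (G2),
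\[
\E\sup_S\mathsf p(Sg)\lesssim\sum_{j\ge1}2^{-j}\Big(\E\,\mathsf p(g)+\varsigma\,\mathsf h(\mathcal S,2^{-j})^{1/2}\Big),
\]
and \eqref{eq:dudley} concludes.
\end{proof}

\subsection{Wick ordering with frozen operators}\label{sec:wick}

We now write $\phi=\phi_\alpha$, and we let $\phi'$ be an independent copy, with expectation $\E'$. Let $Q$ be a real-multilinear map that involves only finitely many frequencies. Its Wick products are $:\!Q(\phi)\!:\,=Q(\phi)$ and
\begin{align*}
:\!Q(\phi,\phi)\!:\;&=Q(\phi,\phi)-\E'Q(\phi',\phi'),\\
:\!Q(\phi,\phi,\phi)\!:\;&=Q(\phi,\phi,\phi)-\E'\big[Q(\phi',\phi',\phi)+Q(\phi',\phi,\phi')+Q(\phi,\phi',\phi')\big].
\end{align*}
Let $\mathcal X=\mathcal A\times B^s$, with the sum of the two norms. For $\bv=(A,w)\in\mathcal X$, we set $\bv[\phi]=A\phi+w$. An operator $B\in\mathcal A$ acts on $\mathcal X$ by $B\bv=(BA,Bw)$.

Given $\bv_i=(A_i,w_i)$, we define $\mathbf R_\Omega(\bv_1,\bv_2,\bv_3)$ as follows. We expand $\mathcal R_\Omega(\bv_1[\phi],\bv_2[\phi],\bv_3[\phi])$ by multilinearity, split each $\phi$ as $\sum_NP_N\phi$, and replace each term by its Wick product. The $A_i$ and $w_i$ are treated as constants in this operation. We define $\mathbf V_\Omega(\bv_2,\bv_3)$ from $\mathcal V_\Omega$ in the same way.

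For each value of $\phi$, these expressions are linear in $\bv_1,\bv_3$ and antilinear in $\bv_2$. They are given by explicit formulas, so they may afterwards be evaluated at $\bv_i$ that depend on $\phi$.

\begin{lemma}\label{lem:wick}
Let $\chi$ be finitely supported. Let $\bv=(A,w)$ with $AA^*=|\chi|^2$ and $w$ smooth, and put $v=\bv[\phi]$. Define the multiplier $\rho=\rho(\chi)$ by $\rho_n=d_n\lambda_n^{-2\alpha}|\chi_n|^2$. Then
\[
\mathbf V_\Omega(\bv,\bv)=\mathcal V_\Omega(v,v),\qquad\mathbf R_\Omega(\bv,\bv,\bv)=\mathcal R_\Omega(v,v,v)+2\,\mathbf 1_{\Omega=0}\,\rho v.
\]
\end{lemma}

\begin{proof}
At every point of the sphere,
\[
\E'\big[\pi_nA\phi'\;\overline{\pi_{n'}A\phi'}\big]=\mathbf 1_{n=n'}\rho_n,\qquad\E'\big[\pi_nA\phi'\;\pi_{n'}A\phi'\big]=0.
\]
The contraction in $\mathcal V_\Omega$ is thus a constant function, which $1-\pi_0$ removes. In $\mathcal R_\Omega$, contracting the first two arguments forces $n_1=n_2$, and then $n_3=n_0$. In that case $\Omega=0$ and $\eta(\vec n)=-\mathbf 1_{n_1=n_0}$, so the contraction equals $-\rho v$. The same holds for the last two arguments, and the remaining contraction vanishes.
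\end{proof}

Note that $\rho_n\le2|\chi_n|^2$. The following proposition is the core of the paper.

\begin{proposition}\label{prop:key}
There are $q\in(2,\infty)$, $c>0$ and a random variable $\Xi\ge1$ with $\E\exp(c\,\Xi^{2/3})<\infty$ such that the following holds whenever $\Xi<\infty$. For all $\bv_i\in\mathcal X$, the series defining $\mathbf R$ and $\mathbf V$ converge absolutely, and
\[
\|\mathbf R_\Omega(\bv_1,\bv_2,\bv_3)\|_{\ell^q_\Omega B^s}\le\Xi\prod_{i=1}^3\|\bv_i\|_{\mathcal X},\qquad
\|\mathbf V_\Omega(\bv_2,\bv_3)\|_{\ell^q_\Omega\mathcal Y}\le\Xi\,\|\bv_2\|_{\mathcal X}\|\bv_3\|_{\mathcal X}.
\]
\end{proposition}

\section{Multilinear estimates}\label{sec:multi}

Set
\[
\gamma=\min\big(s-\tfrac14,\ \alpha-\tfrac12-s\big)>0,\qquad\text{so that}\quad\alpha-\tfrac34\ge2\gamma.
\]
Let $J\subset\{1,2,3\}$. For $j\in J$, let $z_j=P_{N_j}\phi^{(j)}$, where the $\phi^{(j)}$ are independent copies of $\phi$. Put $M=\max_{j\in J}N_j$, with $M=1$ if $J$ is empty.

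Insert $z_j$ in the $j$-th argument of $(\mathcal R_\Omega)_\Omega$ for each $j\in J$. We denote by $\|\mathcal R\|_J$ the norm of the resulting multilinear map from $(B^s)^{3-|J|}$ to $\ell^q_\Omega B^s$. For $J\subset\{2,3\}$ we define $\|\mathcal V\|_J$ likewise, with target $\ell^q_\Omega\mathcal Y$.

\begin{proposition}\label{prop:indep}
If $q$ is large enough, then $\E\|\mathcal R\|_J\lesssim M^{-\gamma/8}$ and $\E\|\mathcal V\|_J\lesssim M^{-\gamma/8}$.
\end{proposition}

By the definition of $B^s$, it suffices to consider inputs $f_i=P_{N_i}f_i$ with $\|f_i\|=N_i^{-s}$ for $i\notin J$. We put $f_j=z_j$ for $j\in J$. In the proof, $Z$ denotes a random variable, tame at scale $M$, that may change from line to line. It never depends on $\Omega$, on the output frequency, or on the inputs $f_i$, $i\notin J$, and their frequencies.

\subsection{The potential}

Suppose first that there are two Gaussian factors $z,z'$, of frequencies $M_1=M\ge M_2$. Consider
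\[
W_\tau=\sum_{\pm\lambda_m^2\pm\lambda_{m'}^2=\tau}\pi_mz\;\pi_{m'}z',
\]
with any choice of signs and of complex conjugates. Only $O(M^2)$ values of $\tau$ occur, and each sum has at most $M_2$ terms. Therefore
\[
\E|W_\tau(x)|^2\lesssim M_2(M_1M_2)^{1-2\alpha}\le M^{3-4\alpha}.
\]
As $W_\tau$ has degree $O(M)$, Bernstein's inequality gives $\|W_\tau\|_{L^\infty}\lesssim M^{2/p}\|W_\tau\|_{L^p}$. Together with (G1), this yields
\begin{equation}\label{eq:W}
\sup_\tau\|W_\tau\|_{L^\infty}\le ZM^{\frac32-2\alpha}.
\end{equation}

Let $N_*=\max(N_2,N_3)$. We claim that
\begin{equation}\label{eq:Vsup}
\sup_\Omega\|\mathcal V_\Omega(f_2,f_3)\|_{\mathcal Y}\le ZN_*^{-\gamma}.
\end{equation}
Since only $O(N_*^2)$ values of $\Omega$ occur, this proves the bound on $\|\mathcal V\|_J$ for large $q$. For fixed $\Omega$, each of $n_2,n_3$ determines the other.

If $|J|=2$, \eqref{eq:Vsup} follows from \eqref{eq:W}. If $J$ is empty, \eqref{eq:BGT} gives
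\[
\|\overline{\pi_{n_2}f_2}\,\pi_{n_3}f_3\|_{\mathcal Y}\lesssim(N_2N_3)^{1/4}\|\pi_{n_2}f_2\|\|\pi_{n_3}f_3\|,
\]
and the sum is $\lesssim(N_2N_3)^{1/4-s}$.

If $|J|=1$, let $f$ be the other input and $N'$ its frequency. We use the $L^\infty$ bound of Proposition \ref{prop:star} for the $L^2$ part of the norm. For the operator part we use \eqref{eq:star} with the degrees $n,n,n'$, where the factor is $(\jb m\jb{n'})^{1/4}$ for every $n$. Thus
\[
\|g_m\,\pi_{n'}f\|_{\mathcal Y}\le Z\big(M^{1/2}+(MN')^{1/4}\big)\|\pi_{n'}f\|.
\]
There are at most $\min(M,N')$ terms, so the total is at most
\[
ZM^{-\alpha}\big(M^{1/2}+(MN')^{1/4}\big)\min(M,N')^{1/2}N'^{-s}.
\]
This is bounded by $ZM^{1-\alpha-s}$ if $N'\le M$, and by $ZM^{3/4-\alpha}N'^{1/4-s}$ otherwise. This proves \eqref{eq:Vsup}.

\subsection{The remainder: reduction to a fixed resonance level}

We write $\mathcal R_\Omega$ for $\mathcal R_\Omega(f_1,f_2,f_3)$ and put $K=\max(M,N_{\med})$. Only output frequencies $N_0\lesssim N_{\max}$ occur. We shall prove that
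\begin{equation}\label{eq:fine}
N_0^s\sup_\Omega\|P_{N_0}\mathcal R_\Omega\|\le ZK^{-\gamma/2}.
\end{equation}
Let us check that this suffices. Let $f_j$ be the input of highest frequency. Fix the degrees of the two other inputs, and let $F$ be the product of their components. For given $\Omega$ and $n_0$, at most one $n_j$ contributes. So, ignoring conjugates, this part of $\mathcal R_\Omega$ has squared $\ell^2_\Omega L^2$ norm at most
\[
\sum_{n_0,n_j}\|\pi_{n_0}(F\,\pi_{n_j}f_j)\|^2\le\|F\|_{L^\infty}^2\|f_j\|^2.
\]
We sum over the two fixed degrees, using $\sum_{n\sim N}\|\pi_nf\|_{L^\infty}\lesssim N\|f\|$. Since $\|z_i\|\le ZN_i^{1-\alpha}\le ZMN_i^{-s}$ for $i\in J$, we obtain
\[
N_0^s\|P_{N_0}\mathcal R_\Omega\|_{\ell^2_\Omega L^2}\le Z(N_0/N_{\max})^sK^5.
\]
Interpolation with \eqref{eq:fine} gives, for large $q$,
\[
N_0^s\|P_{N_0}\mathcal R_\Omega\|_{\ell^q_\Omega L^2}\le Z(N_0/N_{\max})^{2s/q}K^{-\gamma/4}.
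\]
Summing over $N_0\lesssim N_{\max}$, we get $\|\mathcal R\|_J\le ZM^{-\gamma/4}$, as required.

\subsection{Proof of \texorpdfstring{\eqref{eq:fine}}{the fixed level bound}}

In the first two cases we test $\mathcal R_\Omega$ against a unit vector $f_0\in\mathcal H_{N_0}$, and we write $\xi_i(n)=\|\pi_nf_i\|$.

\medskip
\noindent\textbf{Case 1: no Gaussian factor.}
By \eqref{eq:BGT}, each quadruple contributes $\lesssim(N_{\med}N_{\min})^{1/4}\prod\xi_i(n_i)$. By Lemma \ref{lem:count}(d), the left side of \eqref{eq:fine} is
\[
\lesssim N_0^sN_{\med}^{\frac14+\eps}N_{\min}^{\frac14}(N_1N_2N_3)^{-s}\lesssim K^{-\gamma+\eps}.
\]

\medskip
\noindent\textbf{Case 2: one Gaussian factor.}
Let $N'\ge N''$ be the frequencies of the two other inputs, and $\xi',\xi''$ their sequences. Here $K=\max(M,N'')$.

Suppose that $N_0\le16N'$. Among the three non-Gaussian degrees, the largest is then of size $N'$, and the other two are of sizes $N_0$ and $N''$ in some order. By \eqref{eq:star}, each quadruple contributes at most
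\[
ZM^{\frac14-\alpha}(N'N''/N_0)^{1/4}\,\xi_0\,\xi'\xi''.
\]
We apply Lemma \ref{lem:count}(d), with the sequence $\mathbf 1_{m\sim M}$ in the Gaussian position. This bounds the left side of \eqref{eq:fine} by
\[
ZK^\eps M^{\frac34-\alpha}(N_0/N')^{s-\frac14}N''^{\frac14-s}\le ZK^{-\gamma+\eps}.
\]

Suppose that $N_0>16N'$. Then $M\approx N_0\approx K$, and by \eqref{eq:star} each quadruple contributes at most $ZM^{1/2-\alpha}(N''/N')^{1/4}\xi_0\xi'\xi''$. By Lemma \ref{lem:count}(a) and (b),
\[
\sum_\Gamma\xi_0\xi'\xi''\le\Big(\sum_\Gamma\xi_0^2\Big)^{1/2}\Big(\sum_\Gamma\xi'^2\xi''^2\Big)^{1/2}\lesssim M^\eps N'^{1/2}(N'N'')^{-s}.
\]
The left side of \eqref{eq:fine} is then at most $ZM^{s+\frac12-\alpha}(N'N'')^{\frac14-s}\le ZM^{-\gamma}$.

\medskip
\noindent\textbf{Case 3: two Gaussian factors.}
Let $M_1=M\ge M_2$ be their frequencies. Let $f$ be the third input, with frequency $N'$ and degree index $n'$. Here $K=M$.

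Suppose that $N'\ge C_1M^2$, with $C_1$ large. Then $N_0\approx N'$, and $\eta(\vec n)$ depends only on $(n_0,n')$. Up to conjugates,
\[
\mathcal R_\Omega=\sum_{n_0,n'}\eta\;\pi_{n_0}(W_\tau\,\pi_{n'}f),
\]
where $\tau$ is determined by $(\Omega,n_0,n')$ and $|\tau|\lesssim M^2$. Consecutive eigenvalues at frequency $N'$ differ by $\gtrsim N'\ge M^2$. So, for fixed $\Omega$, each $n_0$ is coupled to $O(1)$ values of $n'$, and conversely. Thus \eqref{eq:fine} follows from \eqref{eq:W}.

Suppose that $N'<C_1M^2$. All dimensions, and the number of triples $(\Omega,N_0,N')$, are now polynomial in $M$. The map $f\mapsto P_{N_0}\mathcal R_\Omega$ is a matrix that is bilinear in two independent Gaussian vectors. Its coefficient tensor is
\[
\mathcal T=\sum_\Gamma\eta(\vec n)\Psi_{\vec n},
\]
multiplied by diagonal weights of size $(M_1M_2)^{-\alpha}$. By (G3), it suffices to show that
\begin{equation}\label{eq:Theta}
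\Theta:=(N_0/N')^{2s}(M_1M_2)^{-2\alpha}\|\mathcal T\|^2\lesssim M^{-2\gamma+\eps}
\end{equation}
for each of the four flattenings that separate $n_0$ from $n'$. Put $\Pi=(N_0N'M_1M_2)^{1/2}$. We shall use
\[
N_0/N'\lesssim M,\qquad 2s+1-2\alpha\le-2\gamma,\qquad\tfrac32-2\alpha\le-2\gamma.
\]

\emph{The index $n_0$ is isolated.} By (S), Lemma \ref{lem:Psi} and Lemma \ref{lem:count}(b), $\|\mathcal T\|^2\lesssim M^{1+\eps}\Pi/N_0$. Hence
\[
\Theta\lesssim(N_0/N')^{2s-\frac12}M^{\frac32-2\alpha+\eps}\lesssim M^{2s+1-2\alpha+\eps}.
\]

\emph{The index $n'$ is isolated.} Given $n'$, there are $O(M^\eps M_2)$ quadruples, by Lemma \ref{lem:count}(a). So (S) gives $\|\mathcal T\|^2\lesssim M^\eps M_2\Pi/N'$, and
\[
\Theta\lesssim(N_0/N')^{2s+\frac12}M^{\frac12-2\alpha+\eps}M_2^{\frac32-2\alpha}\lesssim M^{2s+1-2\alpha+\eps}.
\]

\emph{The index $n_0$ is grouped with the Gaussian of frequency $M_a$, and $n'$ with that of frequency $M_b$,} where $\{a,b\}=\{1,2\}$. We view $\mathcal T$ as a block matrix with rows $(n_0,m_a)$ and columns $(n',m_b)$. By Lemma \ref{lem:count}(a) and (c), each column has $O(M^\eps)$ nonzero blocks, and each row has $O(M^\eps\nu)$, where
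\[
\nu=1+M_b\mathbf 1_{N'=M_b}.
\]
By Lemma \ref{lem:Psi}, the squared norm of a block is $O(\Pi)$, and it is $O(\Pi/N_0)$ if $N_0\ge8M_a$. We now apply Schur's test. If $N_0<8M_a$, then
\[
\Theta\lesssim M^\eps N_0^{2s+\frac12}N'^{\frac12-2s}(M_aM_b)^{\frac12-2\alpha}\nu\lesssim M^\eps M_a^{2s+1-2\alpha}M_b^{\frac32-2\alpha}.
\]
If $N_0\ge8M_a$, then
\[
\Theta\lesssim M^\eps(N_0/N')^{2s-\frac12}(M_aM_b)^{\frac12-2\alpha}\nu.
\]
When $N'\ne M_b$, this is $\lesssim M^{2s-2\alpha+\eps}$. When $N'=M_b$, the condition $n_0\le n'+m_a+m_b$ forces $N_0\lesssim N'$, so it is $\lesssim M^\eps(M_aM_b)^{3/2-2\alpha}$. This proves \eqref{eq:Theta}.

\medskip
\noindent\textbf{Case 4: three Gaussian factors.}
Here $K=M=N_{\max}$, and Lemma \ref{lem:count}(a) gives $\#\Gamma\lesssim M^\eps N_{\med}N_{\min}$. By independence and Lemma \ref{lem:Psi},
\begin{align*}
N_0^{2s}\,\E\|P_{N_0}\mathcal R_\Omega\|^2&\lesssim N_0^{2s}(N_1N_2N_3)^{-2\alpha}\sum_\Gamma\|\Psi_{\vec n}\|_{\HS}^2\\
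&\lesssim N_0^{2s+\frac12}M^{\frac12-2\alpha+\eps}(N_{\med}N_{\min})^{\frac32-2\alpha}\lesssim M^{-2\gamma+\eps}.
\end{align*}
There are polynomially many pairs $(\Omega,N_0)$, so (G1) gives \eqref{eq:fine}. The proof of Proposition \ref{prop:indep} is complete.\qed

\subsection{Uniformity in the operators: proof of Proposition \ref{prop:key}}

We treat $\mathbf R$; the argument for $\mathbf V$ is the same. Fix $J$ and $(N_j)_{j\in J}$. Let $Q\big((f_j)_{j\in J}\big)$ denote $(\mathcal R_\Omega)_\Omega$, regarded as a multilinear map from $(B^s)^{3-|J|}$ to $\ell^q_\Omega B^s$ in its other arguments. It is bounded, by Proposition \ref{prop:indep} with no Gaussian factor. Set
\[
\Xi_{J,(N_j)}=\sup_{S_j\in\mathcal S}\big\|:\!Q\big((S_jP_{N_j}\phi)_{j\in J}\big)\!:\big\|.
\]
We claim that
\begin{equation}\label{eq:XiJ}
\E\,\Xi_{J,(N_j)}\lesssim M^{-\gamma/8}.
\end{equation}
Let $r=|J|\ge1$, and realize $\phi$ as $r^{-1/2}\sum_{j\in J}\phi^{(j)}$. The differences $\phi^{(j)}-r^{-1/2}\phi$ are centered Gaussian and independent of $\phi$. The covariance of two distinct ones is $-1/r$ times that of $\phi$. Expanding by multilinearity, we find for deterministic $S_j$ that
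\[
:\!Q\big((S_jP_{N_j}\phi)_j\big)\!:\;=r^{r/2}\,\E\big[Q\big((S_jz_j)_j\big)\,\big|\,\phi\big].
\]
By Jensen's inequality, it is enough to bound $\E\sup_{S_j}\|Q((S_jz_j)_j)\|$.

We have $S_jz_j=L^{-\alpha/2}S_jg^{(j)}$, with independent standard Gaussian vectors $g^{(j)}\in\mathcal H_{N_j}$. We apply Lemma \ref{lem:chain} to each $g^{(j)}$ in turn, conditionally on the others. The suprema over the other arguments are included in the seminorm. At each step, $S_jz_j$ is replaced either by $z_j$, or by $N_j^{1/2+\eps}L^{-\alpha/2}h$ with a supremum over unit vectors $h\in\mathcal H_{N_j}$. In the second case,
\[
\|N_j^{\frac12+\eps}L^{-\alpha/2}h\|_{B^s}\lesssim N_j^{s+\frac12-\alpha+\eps}\le N_j^{-\gamma/2}.
\]
Therefore, by Proposition \ref{prop:indep},
\[
\E\,\Xi_{J,(N_j)}\lesssim\sum_{J'\subset J}\Big(\prod_{j\in J\setminus J'}N_j^{-\gamma/2}\Big)\,\E\|\mathcal R\|_{J'}\lesssim M^{-\gamma/8},
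\]
which is \eqref{eq:XiJ}.

Let $\Xi$ be $1$ plus the sum of all the $\Xi_{J,(N_j)}$ and of their analogues for $\mathbf V$. Each term is the norm of a polynomial of degree at most $3$ in finitely many Gaussians, with values in a space of bounded functions on $\mathcal S^J$. By (G1) and \eqref{eq:XiJ}, $(\E\,\Xi^p)^{1/p}\lesssim p^{3/2}$, which gives the exponential moment. Finally, the bounds pass from $S_j\in\mathcal S$ to arbitrary $A_j\in\mathcal A$ by multilinearity and the definition of the norm of $\mathcal A$.\qed

\section{Proof of the main theorems}\label{sec:proof}

We fix a realization of $\phi$ with $\Xi<\infty$. The rest of the argument is deterministic.

\subsection{The fixed point}

Define
\[
\mathbf N_\Omega(\bv_1,\bv_2,\bv_3)=2\mathcal D\big(\mathbf V_\Omega(\bv_2,\bv_3)\big)\bv_1+\big(0,\mathbf R_\Omega(\bv_1,\bv_2,\bv_3)\big).
\]
By Proposition \ref{prop:key} and \eqref{eq:A}, $\mathbf N$ maps $\mathcal X^3$ to $\ell^q_\Omega\mathcal X$ with norm $\lesssim\Xi$.

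For a compact interval $I$, let $\mathbb A_I$ be the Banach space of functions on $I$ of the form
\[
\bv(t)=\sum_ke^{i\theta_kt}\bv_k,\qquad\theta_k\in\R,\quad\bv_k\in\mathcal X,
\]
normed by the infimum of $\sum\|\bv_k\|_{\mathcal X}$. It embeds in $C(I;\mathcal X)$. It contains $C^2(I;\mathcal X)$, as one sees by periodic extension. For $t_0\in I$, set
\[
\mathcal I(\bv_1,\bv_2,\bv_3)(t)=\sum_\Omega\int_{t_0}^te^{it'\Omega}\,\mathbf N_\Omega\big(\bv_1(t'),\bv_2(t'),\bv_3(t')\big)\,dt'.
\]

\begin{lemma}\label{lem:duh}
If $|I|\le2$, then
\[
\|\mathcal I(\bv_1,\bv_2,\bv_3)\|_{\mathbb A_I}\lesssim|I|^{1/q}\,\Xi\prod_{i=1}^3\|\bv_i\|_{\mathbb A_I},\qquad\Big\|\int_{t_0}^t\bv\Big\|_{\mathbb A_I}\lesssim|I|\,\|\bv\|_{\mathbb A_I}.
\]
\end{lemma}

\begin{proof}
In the scalar version of $\mathbb A_I$, which is a Banach algebra, we have
\[
\Big\|\int_{t_0}^te^{i\theta t'}dt'\Big\|\lesssim\min(|I|,|\theta|^{-1}).
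\]
This is clear if $|\theta||I|\ge1$. Otherwise, expand in powers of $t-t_0$ and use $\|t-t_0\|\lesssim|I|$, which follows from the Fourier series of a triangular wave. This proves the second estimate.

For the first, it suffices to take each $\bv_i$ to be a single exponential. We then use H\"older's inequality in $\Omega$ and the bound
\[
\big\|\min(|I|,|\Omega+\theta|^{-1})\big\|_{\ell^{q'}_\Omega}\lesssim|I|^{1/q},
\]
which is uniform in $\theta\in\R$.
\end{proof}

Given $\chi\in\ell^\infty$ and $w_0\in B^s$, we consider the following equation for $\bv=(U,w)$, with $t_0=0$:
\begin{equation}\label{eq:fp}
\bv(t)=(\chi,w_0)-i\kappa\Big(\mathcal I(\bv,\bv,\bv)(t)-2\int_0^t\rho(\chi)\bv(t')\,dt'\Big).
\end{equation}
Let $\|\chi\|_{\ell^\infty}+\|w_0\|_{B^s}\le\Lambda$ and $T=c(\Lambda^2\Xi)^{-q}$, with $c$ small. By Lemma \ref{lem:duh}, the right side is a contraction of the ball of radius $4\Lambda$ in $\mathbb A_{[-T,T]}$. The same lemma shows that the fixed points satisfy
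\begin{equation}\label{eq:lip}
\|\bv-\bv'\|_{\mathbb A_{[-T,T]}}\lesssim\|\chi-\chi'\|_{\ell^\infty}+\|w_0-w_0'\|_{B^s}.
\end{equation}
Moreover, \eqref{eq:fp} has at most one solution in $\mathbb A_I$ for any interval $I\subset[-T,T]$ containing $0$. Indeed, if two solutions agree at $t_0$, then Lemma \ref{lem:duh} shows that they agree on a short interval around $t_0$.

\subsection{Proof of Theorem \ref{thm:lip}}

Let $\chi$ be finitely supported and $w_0$ smooth. Let $u$ be the maximal smooth solution of \eqref{NLS} with datum $\chi\phi+w_0$. Put $v=e^{itL}u$ and $V=|u|^2-\|u\|^2$. The map $t\mapsto\mathcal D(V(t))$ is smooth with values in $\mathcal A$. We can therefore solve, in $\mathcal A$, the linear equation
\[
i\partial_tU=2\kappa\big(\mathcal D(V)-\rho(\chi)\big)U,\qquad U(0)=\chi.
\]
The generator is self-adjoint and preserves each $E_n$, so $U(t)U(t)^*=|\chi|^2$. In particular $U(t)\phi$ involves only finitely many frequencies, and $w=v-U\phi$ is smooth. Let $\bv=(U,w)$. By \eqref{eq:dec} and Lemma \ref{lem:wick},
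\[
V=\sum_\Omega e^{it\Omega}\mathbf V_\Omega(\bv,\bv),\qquad
i\partial_tv=2\kappa\big(\mathcal D(V)-\rho(\chi)\big)v+\kappa\sum_\Omega e^{it\Omega}\mathbf R_\Omega(\bv,\bv,\bv).
\]
Subtracting the equation for $U\phi$, we see that $\bv$ solves \eqref{eq:fp}. It belongs to $\mathbb A_I$ for every compact interval $I$ in the lifespan of $u$. By uniqueness, it agrees with the fixed point wherever both are defined.

It follows that $\|u(t)\|_{H^s}\le\|\chi\phi\|_{H^s}+C\Lambda$ as long as $u$ exists and $|t|\le T$. By the local theory of \cite{BGT05}, which does not depend on the sign $\kappa$, a smooth solution persists while its $H^s$ norm stays bounded, for $s>\frac14$. So $u$ exists on $[-T,T]$, and \eqref{eq:lip} gives the Lipschitz estimate.\qed

\subsection{Conclusion}

We now prove Theorem \ref{thm:main}. Choose $\alpha_0$ with $s+\frac12<\alpha_0<\alpha$, and apply all of the above to $\phi=\phi_{\alpha_0}$, with $\Lambda=1$ and $w_0=0$. The tail bound on $T$ follows from the exponential moment of $\Xi$. We have $\phi_\alpha=\zeta\phi$ with $\zeta_n=\lambda_n^{\alpha_0-\alpha}$. Let $\bv=(U^\infty,w)$ be the solution of \eqref{eq:fp} with $\chi=\zeta$, and define
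\[
u=e^{-itL}\bv[\phi].
\]

Let $(\chi^j)$ be as in the statement, and let $\bv^j=(U^j,w^j)$ be the solution associated with $\chi^j\zeta$. Since $\zeta_n\to0$, we have $\chi^j\zeta\to\zeta$ in $\ell^\infty$. By \eqref{eq:lip}, $\bv^j\to\bv$ in $\mathbb A_{[-T,T]}$. In particular $U^\infty(U^\infty)^*=\zeta^2$. So $U^\infty=U\zeta$ with $U$ unitary on each $E_n$, and $U^\infty\phi=U\phi_\alpha$. This proves (3).

For each $n$, the quantity $\sup_t\|\pi_n(U^j-U^\infty)\phi\|$ tends to $0$ and is at most $2\|\pi_n\phi_\alpha\|$. Almost surely $\phi_\alpha\in H^\sigma$ for all $\sigma<\alpha-1$. Dominated convergence and Theorem \ref{thm:lip} then give (1).

It remains to prove (2). The projectors $P_{\le N}$ are uniformly bounded on $\mathbb A_{[-T,T]}$ and converge strongly on $B^s$. Moreover, $U^\infty$ is a limit of the $U^j$, each of which vanishes on $E_n$ for large $n$. Hence $\bv_N:=P_{\le N}\bv$ converges to $\bv$ in $\mathbb A_{[-T,T]}$. Lemma \ref{lem:wick} applies to $\bv_N(t)$ with the multiplier $\zeta\mathbf 1_{n\le N}$. Together with \eqref{eq:dec}, it gives
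\[
\int_0^te^{it'L}\mathcal N\big(P_{\le N}u(t')\big)\,dt'=\Big(\mathcal I(\bv_N,\bv_N,\bv_N)(t)-2\int_0^t\rho(\zeta)\bv_N(t')\,dt'\Big)[\phi].
\]
The map $\bv\mapsto\bv[\phi]$ is bounded from $\mathcal X$ to $H^{-1}$. By Lemma \ref{lem:duh} and \eqref{eq:fp}, the right side converges in $C([-T,T];H^{-1})$ to $i\kappa\big(e^{itL}u(t)-\phi_\alpha\big)$. This is (2), and the proof of Theorem \ref{thm:main} is complete.\qed

\end{document}
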